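\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{mainthm1}{Main Theorem 1}
\newtheorem*{mainthm2}{Main Theorem 2}
\newtheorem*{mainthm3}{Main Theorem 3}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A'}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\graph}{graph}

\title{The sharp regularity for the dimension of Weierstrass-type functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

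\begin{abstract}
Let $W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$, where $1/b<\lambda<1$, the number $1/b$ is not an algebraic integer, and $\phi$ is periodic and H\"older continuous with an exponent larger than $-\log_b\lambda$. We prove that if $\phi$ has a modulus of continuity satisfying Osgood's condition $\int_0dt/\omega(t)=\infty$, then either $W$ has such a modulus too, or the graph of $W$ and the lift of Lebesgue measure to it both have Hausdorff dimension $2+\log_b\lambda$. The assertion about the measure fails for every modulus that violates Osgood's condition. For integer $b$ and every $\beta<1$, we also construct a $\beta$-H\"older function $\phi$ for which the Hausdorff dimension of the graph is smaller than its box dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Weierstrass-type functions
\begin{equation}\label{eq:W}
W(x)=\sum_{n=0}^{\infty}\lambda^n\phi(b^nx),\qquad x\in\R,
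\end{equation}
where $b>1$, $1/b<\lambda<1$, and the generator $\phi:\R\to\R$ is $\Z$-periodic. Put
$$\kappa=-\log_b\lambda\in(0,1),\qquad D=2-\kappa .$$
\emph{We assume throughout that $\phi$ is H\"older continuous with some exponent $\beta\in(\kappa,1]$.} Write $\graph W=\{(x,W(x)):x\in[0,1)\}$, and let $\mu$ be the image of Lebesgue measure on $[0,1)$ under $x\mapsto(x,W(x))$.

For the box dimension, this assumption already gives a dichotomy: either $W$ is $\beta$-H\"older, or $\dim_B\graph W=D$ (Lemma \ref{lem:dicho}). For the Hausdorff dimension, the dichotomy has been proved for analytic and for smooth generators \cite{RS,LPTX,Liu}. We ask how much regularity it requires, and whether it holds in the whole H\"older class.

By a \emph{modulus} we mean a continuous, non-decreasing, concave function $\omega:[0,\infty)\to[0,\infty)$ whose only zero is $0$. A function $f$ \emph{has modulus} $\omega$ if $|f(x)-f(y)|\le C\omega(|x-y|)$ for some constant $C$. We call $\omega$ an \emph{Osgood modulus} if
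\begin{equation}\label{eq:osgood}
\int_0^1\frac{dt}{\omega(t)}=\infty,\qquad\text{or equivalently}\qquad\sum_{k\ge0}\frac{2^{-k}}{\omega(2^{-k})}=\infty .
\end{equation}
For instance, moduli that behave near $0$ like $t$, $t\log\frac1t$ or $t\log\frac1t\log\log\frac1t$ are Osgood, while those that behave like $t(\log\frac1t)^{1+\eps}$ are not.

\begin{mainthm1}
Suppose that $1/b$ is not an algebraic integer and that $\phi$ has an Osgood modulus. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $W$ has an Osgood modulus, and $\dim_H\graph W=1$.
\item[(ii)] $\mu$ is exact dimensional of dimension $D$, and
$$\dim_H\graph W=\dim_B\graph W=D.$$
\end{enumerate}
\end{mainthm1}

The hypothesis on $b$ holds for all integers, all rational numbers and all transcendental numbers $b>1$. The next theorem shows that condition \eqref{eq:osgood} cannot be weakened at all.

\begin{mainthm2}
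Let $b>1$, $\lambda\in(1/b,1)$ and $\eps>0$, and let $\omega$ be a modulus that is not Osgood. There is a $\Z$-periodic function $\phi$, which has modulus $\omega$ and is H\"older continuous with every exponent less than $1$, such that $\dim_B\graph W=D$ while $\mu$ is carried by a set of Hausdorff dimension at most $1+\eps$.
\end{mainthm2}

When $1+\eps<D$, such a function satisfies neither (i) nor (ii). In each H\"older class, the dimension of the graph itself can drop.

\begin{mainthm3}
Let $b\ge2$ be an integer, $\lambda\in(1/b,1)$, $\beta\in(\kappa,1)$ and $\eps>0$. There is a $\Z$-periodic $\beta$-H\"older function $\phi$ such that
$$\dim_B\graph W=2-\kappa\qquad\text{and}\qquad\dim_H\graph W\le2-\frac{\kappa}{\beta}+\eps .$$
\end{mainthm3}

\begin{remark}
Two questions are not settled here. Main Theorem 1 omits countably many algebraic bases, among them the golden ratio. Also, Osgood's condition is the exact threshold for the measure $\mu$, but for the set $\graph W$ we leave open the moduli that are not Osgood and are $O(t^{\beta})$ for every $\beta<1$.
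\end{remark}

{\bf Some applications.} A continuous periodic function $\phi$ belongs to the Zygmund class if $\phi(x+t)+\phi(x-t)-2\phi(x)=O(|t|)$. Such a function has modulus $t\log\frac1t$ near $0$, and it may be nowhere differentiable.

\begin{corollary}\label{cor:zygmund}
Suppose that $1/b$ is not an algebraic integer, and let $\phi$ be a non-constant function in the Zygmund class. Suppose also that $\phi$ attains its minimum at $0$, or that no power $b^n$ with $n\ge1$ is rational. Then $\dim_H\graph W=D$ for every $\lambda\in(1/b,1)$.
\end{corollary}

For example, the generator $\phi$ may itself be the Takagi function $\sum_{k\ge0}2^{-k}\operatorname{dist}(2^kx,\Z)$.

\medskip
{\bf Historical remarks.}
The box dimension of $\graph W$ was found by Kaplan, Mallet-Paret and Yorke \cite{KMY} for smooth generators, and by Hu and Lau \cite{HL} for Lipschitz generators; see also \cite{BH}. Mandelbrot \cite{Ma} conjectured that the Hausdorff dimension is $D$ when $\phi$ is the cosine. Lower bounds were obtained in \cite{MW,PU}. Przytycki and Urba\'nski \cite{PU} also showed that the formula can fail for a discontinuous generator, the Rademacher function, when $1/\lambda$ is a Pisot number.

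For integer $b$, Ledrappier \cite{Le} related the dimension of $\mu$ to the distribution of certain slopes, which are series in $\phi'$. This led to the proof of Mandelbrot's conjecture for integer bases by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} and Shen \cite{Sh}. Using Hochman's inverse theorem for entropy \cite{Ho}, B\'ar\'any, Hochman and Rapaport \cite{BHR} treated $\phi(x)=\operatorname{dist}(x,\Z)$, and Ren and Shen \cite{RS} proved the dichotomy for all analytic $\phi$. Li, Pan, Tong and Xu \cite[Theorem F]{LPTX} extended it to generators of class $C^r$ with $r>1$.

For non-integer $b$, the cosine was treated by Iuzhakov, as reported in \cite{Liu}. Liu \cite{Liu} proved the dichotomy for analytic $\phi$ and every real $b>1$, and the dimension formula for non-constant $\phi\in C^2$ when $b$ is transcendental. We use the group of phases and the bilateral series in the form given there.

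These proofs of the dimension formula rely on the derivative of $\phi$. A function with an Osgood modulus may be nowhere differentiable, and it may also be locally constant almost everywhere. Our argument therefore uses no slopes and no Ledrappier--Young formula. Its one deep ingredient is Hochman's theorem.

\medskip
{\bf Organization.} Section \ref{sec:main} states Theorems A and B, and derives Main Theorem 1 and Corollary \ref{cor:zygmund}. In \S\ref{sec:entropy} we reduce Theorem A to a statement about entropy, Theorem A'. The entropy increase that we need is proved in \S\ref{sec:increase}, and Theorem A' in \S\ref{sec:Ap}. Section \ref{sec:examples} contains the proofs of Theorem B and of Main Theorems 2 and 3.

\section{Main findings}\label{sec:main}

\subsection{Main findings}
For $t\in\R$ let $\iota(t)=(b^nt\bmod1)_{n\in\Z}$. Let $K$ be the closure of $\iota(\R)$ in $(\R/\Z)^{\Z}$, and let $\nu$ be the Haar probability measure of the compact group $K$. The shift $(\sigma z)_n=z_{n+1}$ is an automorphism of $K$, and $\sigma\iota(t)=\iota(bt)$. The dual group of $K$ is $\Z[b,b^{-1}]$, a number $r$ being identified with the character that equals $e^{2\pi irt}$ at $\iota(t)$. By testing on characters, we see that every continuous function $\Psi$ on $K$ satisfies
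\begin{equation}\label{eq:UE}
\lim_{T\to\infty}\frac1T\int_0^T\Psi(z+\iota(t))\,dt=\int\Psi\,d\nu\qquad\text{uniformly in }z\in K.
\end{equation}

For $z\in K$ and $x\in\R$, define
$$F_z(x)=\sum_{n\in\Z}\lambda^n\big(\phi(z_n+b^nx)-\phi(z_n)\big),$$
and let $\Gamma_z(x)$ be the part of this sum with $n<0$. Since $\beta>\kappa$, both series converge uniformly when $x$ is bounded, and so they are continuous in $(z,x)$. We have
\begin{equation}\label{eq:WF}
W-W(0)=F_0-\Gamma_0,
\end{equation}
and
\begin{equation}\label{eq:cocycle}
F_z(x+y)=F_z(x)+F_{z+\iota(x)}(y),\qquad F_z(y/b)=\lambda F_{\sigma z}(y).
\end{equation}
It follows that
\begin{equation}\label{eq:zoom}
F_z(a+b^{-n}y)=F_z(a)+\lambda^nF_{\sigma^nz+\iota(b^na)}(y)\qquad(n\in\Z).
\end{equation}
In particular, the functions $F_z$ are $\kappa$-H\"older with a common constant.

\begin{definition}
The generator $\phi$ is \emph{degenerate} if $F_z(x)=0$ for all $z\in K$ and $x\in\R$.
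\end{definition}

\begin{thmA}
Suppose that $1/b$ is not an algebraic integer, and that $\phi$ is non-degenerate and has an Osgood modulus. Then $\mu$ is exact dimensional of dimension $D$.
\end{thmA}

{\bf The ideas of Theorem A.}
Let $\alpha$ be the average entropy dimension of the distribution of the values of $F_z$. We have to show that $\alpha=1$. As in \cite{Le}, we compare two phases whose coordinates agree for $n\ge0$. The difference $g$ of the two corresponding functions is $\beta$-H\"older. To a given precision, $g(x)$ is thus determined by far fewer digits of $x$ than $F_z(x)$ is.

Suppose that $\alpha<1$, and restrict $x$ to a set of polynomially small measure on which the values of $g$ are well spread. If $F_z$ has entropy dimension close to $\alpha$ on this set, then its fine digits are almost independent of the early digits of $x$. Locally, $F_z+g$ is then a sum of independent variables, and Hochman's theorem makes its entropy larger. So one of the two functions gains entropy on the set.

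The set in question is cut out by a stopping time. Osgood's condition says precisely what is needed to make the expectation of this stopping time infinite. The gains, although rare, then occupy a positive proportion of all scales, and this contradicts the definition of $\alpha$.

\medskip
The obstruction for other moduli is the following.

\begin{thmB}
Let $b>1$ be arbitrary. Suppose that the image of Lebesgue measure on $[0,1)$ under $\phi$ is purely atomic, with Shannon entropy $h<\infty$ in base $2$. Then $\mu$ is carried by a set of Hausdorff dimension at most $1+h/\log_2(1/\lambda)$.
\end{thmB}

{\bf The ideas of Theorem B.} For typical $x$, the first $n$ terms of \eqref{eq:W} take only about $2^{hn}$ values. Every modulus that is not Osgood admits a Cantor staircase for which $h$ is as small as we wish.

\subsection{Proof of Main Theorem 1}

\begin{lemma}\label{lem:modulus}
The functions $\Gamma_z$ are $\beta$-H\"older with a common constant. If $\phi$ has an Osgood modulus, then there is an Osgood modulus $\tilde\omega(t)=O(t^\beta)$ such that $|\Gamma_z(x)-\Gamma_z(y)|\le\tilde\omega(|x-y|)$ for all $z,x,y$.
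\end{lemma}

\begin{proof}
The first assertion holds because $\sum_{n\ge1}\lambda^{-n}b^{-\beta n}<\infty$. Let $\omega$ be an Osgood modulus of $\phi$. After replacing it by a multiple of $\min\{\omega(t),t^\beta\}$, we may assume that $\omega(t)=O(t^\beta)$ and $|\phi(x)-\phi(y)|\le\omega(|x-y|)$. Put
$$\tilde\omega(t)=\sum_{n\ge1}\lambda^{-n}\omega(b^{-n}t).$$
Only \eqref{eq:osgood} needs to be checked. The function $L(t)=\omega(t)/t$ is non-increasing. Let $A=1+1/(\beta-\kappa)$ and $t\le1$. A term with $b^{-n}t\ge t^A$ is at most $(b\lambda)^{-n}tL(t^A)$. The other terms add up to $O(t^{(A-1)(\beta-\kappa)})=O(t)$. Hence $\tilde\omega(t)=O(tL(t^A))$, and
\[\int_0^1\frac{dt}{tL(t^A)}=\frac1A\int_0^1\frac{ds}{\omega(s)}=\infty.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:dicho}
If $\phi$ is degenerate, then $W=W(0)-\Gamma_0$. Otherwise $\dim_B\graph W=D$.
\end{lemma}

\begin{proof}
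The first assertion is \eqref{eq:WF}. In all cases $W$ is $\kappa$-H\"older on $[0,1]$, so the upper box dimension of its graph is at most $D$. If $\phi$ is non-degenerate, then by \eqref{eq:cocycle} there is $y\in(0,1]$ with $\int|F_z(y)|\,d\nu(z)>0$. By \eqref{eq:UE}, \eqref{eq:zoom} and Lemma \ref{lem:modulus},
$$\lambda^{-n}\int_0^{1/2}|W(a+b^{-n}y)-W(a)|\,da\longrightarrow\frac12\int|F_z(y)|\,d\nu(z).$$
The average oscillation of $W$ over the intervals of a grid of mesh $b^{-n}$ is therefore at least a constant times $\lambda^n$. So the graph meets at least a constant times $b^{2n}\lambda^n=b^{nD}$ squares of that mesh.
\end{proof}

The arithmetic hypothesis on $b$ is used only in the next lemma.

\begin{lemma}\label{lem:flip}
Suppose that $1/b$ is not an algebraic integer and that $\phi$ is non-degenerate. Then there are $z,\xi\in K$ such that $\xi_n=0$ for all $n\ge0$ and $F_{z+\xi}\not\equiv F_z$ on $[0,1]$.
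\end{lemma}

\begin{proof}
Let $K_j=\{\xi\in K:\xi_n=0\text{ for all }n\ge j\}$. This is the annihilator of $b^j\Z[b]$. If the lemma fails, then \eqref{eq:cocycle} shows that $F_{z+\xi}=F_z$ on $\R$ for all $z\in K$, first for $\xi\in K_0$ and then for $\xi\in\sigma^{-j}K_0=K_j$.

Since $1/b$ is not an algebraic integer, $b$ is not a unit of the Noetherian domain $\Z[b]$. Krull's intersection theorem gives $\bigcap_{j\ge0}b^j\Z[b]=\{0\}$, so $\bigcup_jK_j$ is dense in $K$. Thus $F_z$ does not depend on $z$. By the first identity in \eqref{eq:cocycle} it is linear, and by the second it is zero, because $\lambda\ne1/b$. This contradicts non-degeneracy.
\end{proof}

\begin{proof}[Proof of Main Theorem 1]
An Osgood modulus satisfies $\liminf_{t\to0}\omega(t)/t^{1-\eps}=0$ for every $\eps>0$. The graph of a function with such a modulus therefore has lower box dimension $1$ and Hausdorff dimension $1$. If $\phi$ is degenerate, then (i) holds by Lemmas \ref{lem:modulus} and \ref{lem:dicho}. If not, then (ii) follows from Theorem A, Lemma \ref{lem:dicho} and the mass distribution principle. The alternatives exclude each other because $D>1$.
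\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zygmund}]
By Theorem A, it suffices to show that $\phi$ is non-degenerate. In the first case, $F_0\ge\phi-\phi(0)$. In the second case, choose $k\ne0$ with $\hat\phi(k)\ne0$. As $k\notin b^n\Z$ for $n\ne0$, the Fourier coefficient of $z\mapsto F_z(x)$ at $k$ is $\hat\phi(k)(e^{2\pi ikx}-1)$, which is not identically zero.
\end{proof}

\section{Blow-ups and entropy}\label{sec:entropy}

\subsection{Entropy}
From now on, $\log$ and the Shannon entropy $H$ are taken in base $2$, and $I(\cdot\,;\cdot\mid\cdot)$ denotes conditional mutual information. For a real random variable $Y$ and $s\ge0$, put
$$[Y]_s=\big\lfloor2^{\lfloor s\rfloor}Y\big\rfloor .$$
The letter $U$ always stands for a uniform random point of $[0,1)$, and $|E|$ is the Lebesgue measure of $E$. Constants in $O(\cdot)$ may depend on $\phi,b,\lambda,\beta$, but not on the scale parameters. Besides the chain rule and the concavity of conditional entropy, we use the following standard facts; see \cite{CT} and \cite[\S3]{Ho}.

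\begin{enumerate}
\item[(E1)] If $|Y-Y'|=O(2^{-s})$, then replacing $[Y]_s$ by $[Y']_s$ in the argument or in the condition of an entropy changes it by $O(1)$. Also, $H([2^{-s}Y+y]_{s+r})=H([Y]_r)+O(1)$ for every $y\in\R$.
\item[(E2)] If two distributions on a set with $Q$ elements have total variation distance $t$, then their entropies differ by at most $t\log Q+1$.
\item[(E3)] The total variation distance is at most the square root of the relative entropy (Pinsker's inequality).
\item[(E4)] If $Y=O(1)$, $Z$ is discrete and $M,N\ge1$, then
$$\frac1N\sum_{n=0}^{N-1}\frac1MH\big([Y]_{n+M}\mid[Y]_n,Z\big)=\frac1NH\big([Y]_N\mid Z\big)+O(M/N).$$
\end{enumerate}

\subsection{Blow-ups}
For a function $f$ on $[0,1]$ and a dyadic interval $J=[a,a+2^{-k})$, define the blow-up
$$f^J(y)=2^{\kappa k}\big(f(a+2^{-k}y)-f(a)\big),\qquad y\in[0,1].$$
Let $\F$ be the family of functions
$$f_{z,t}(y)=t^{-\kappa}F_z(ty),\qquad z\in K,\quad t\in[1,b].$$
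By \eqref{eq:zoom},
\begin{equation}\label{eq:blowup}
f_{z,t}^J=f_{z',t'},\qquad\text{where }t'=t2^{-k}b^n\in[1,b)\text{ and }z'=\sigma^n(z+\iota(ta)).
\end{equation}
For fixed $J$ and $t$, the map $z\mapsto z'$ preserves $\nu$.

Let $\F^+$ consist of the sums $f+h$, where $f\in\F$, $h(0)=0$ and $|h(x)-h(y)|\le|x-y|^\beta$. A blow-up of level $k$ multiplies the $\beta$-H\"older constant of $h$ by at most $2^{-(\beta-\kappa)k}$. Hence $\F$ and $\F^+$ are closed under blow-ups, and $W^J\in\F^+$ whenever $J$ is short enough. The functions in $\F^+$ are $\kappa$-H\"older with a common constant. Define
$$\alpha=\limsup_{N\to\infty}\frac1N\int H\big([F_z(U)]_N\big)\,d\nu(z)\in[0,1].$$

\begin{thmAp}
Under the hypotheses of Theorem A, we have $\alpha=1$.
\end{thmAp}

The next three lemmas show that $\alpha$ is a lower bound for the entropy of every function in the family, even when $U$ is replaced by a variable that is only roughly uniform. They are estimates by local entropy averages, in the spirit of \cite{HS}.

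\begin{lemma}\label{lem:uniform}
For every $\eps>0$ and all large $N$, every $f\in\F$ satisfies $H([f(U)]_N)\ge(\alpha-\eps)N$.
\end{lemma}

\begin{proof}
Choose a large $M$ with $\int H([F_z(U)]_M)\,d\nu\ge(\alpha-\eps/2)M$, and put
$$\Psi(z)=\int_0^1H\big([F_z(U)+s]_M\big)\,ds=H\big([F_z(U)]_M\big)+O(1).$$
At a given $z$, the integrand is continuous in $z$ for all but countably many $s$. So $\Psi$ is continuous.

Let $f=f_{z,t}$ and $Y=F_z(tU)$. Given $l\ge1$, let $n$ be the least integer with $\lambda^n\le2^{-l}$. Let $A$ be uniform on $[0,t-b^{-n}]$ and independent of $U$. The law of $tU$ dominates $1-b^{-n}$ times the law of $A+b^{-n}U$. By concavity, \eqref{eq:zoom} and (E1),
$$H\big([Y]_{l+M}\mid[Y]_l\big)\ge(1-b^{-n})\,\E\,\Psi\big(\sigma^nz+\iota(b^nA)\big)-O(1).$$
By \eqref{eq:UE}, the right side is at least $(\alpha-\eps/2)M-O(1)$ for large $l$, uniformly in $z$ and $t$. Since $M$ is large, (E4) and (E1) finish the proof.
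\end{proof}

{\bf Notation.} For an integer $n\ge0$, put $\hat n=\lceil n/\kappa\rceil$. The map $n\mapsto\hat n$ is injective. If $f\in\F^+$, then the first $\hat n$ binary digits of $x$ determine $f(x)$ up to $O(2^{-n})$.

For a random point $X$ of $[0,1)$, let $J_k$ be the dyadic interval of level $k$ containing $X$. Put
$$X_k=2^kX-[X]_k,\qquad d_k=1-H\big([X]_{k+1}\mid[X]_k\big)\ge0 .$$
Then $\sum_{j<k}d_j=k-H([X]_k)$. In particular, if $X$ has density at most $B$, then $\sum_kd_k\le\log B$. Given $J_k$, the variable $f(X)$ is a translate of $2^{-\kappa k}f^{J_k}(X_k)$.

\begin{lemma}\label{lem:robust}
For every $\eps>0$ there are $\delta>0$ and $N_0$ with the following property. If $N\ge N_0$, $f\in\F^+$ and $H([X]_{\hat N})\ge\hat N-\delta N$, then $H([f(X)]_N)\ge(\alpha-\eps)N$.
\end{lemma}

\begin{proof}
Let $Y=f(X)$, and let $M$ be large. For every $n$,
$$H\big([Y]_{n+M}\mid[Y]_n\big)\ge H\big([Y]_{n+M}\mid[Y]_n,[X]_{\hat n}\big)=H\big([f^{J_{\hat n}}(X_{\hat n})]_M\mid[X]_{\hat n}\big)+O(1).$$
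If $n$ is large in terms of $M$, then $f^{J_{\hat n}}$ is within $2^{-M}$ of a function in $\F$. Its value is determined up to $O(2^{-M})$ by the first $\hat M$ digits of its argument. Given $[X]_{\hat n}$, the relative entropy of these digits with respect to the uniform distribution has mean
$$\Delta_n=d_{\hat n}+\dots+d_{\hat n+\hat M-1}.$$
By Lemma \ref{lem:uniform} and (E1)--(E3), for such $n$ we obtain
$$H\big([Y]_{n+M}\mid[Y]_n\big)\ge(\alpha-\eps/4)M-O(1)-O\big(M\sqrt{\Delta_n}\big).$$
Sum this over the multiples $n$ of $M$ with $n\le N-2M$. Each $d_k$ occurs at most twice, and only indices $k<\hat N$ occur, so $\sum\Delta_n\le2\delta N$. The Cauchy--Schwarz inequality gives
$$\frac1NH([Y]_N)\ge\alpha-\eps/4-O(1/M)-O\big(\sqrt{\delta M}\big)-o(1)\qquad(N\to\infty).$$
It remains to choose $M$, then $\delta$, and then $N_0$.
\end{proof}

\begin{lemma}\label{lem:atoms}
For every $\eps>0$ there is $m(\eps)$ such that the following holds for $m\ge m(\eps)$. Let $f\in\F^+$, let $X$ have density at most $B$, and put $Y=f(X)$. Then for all but at most $\hat m\log B$ integers $l\ge0$, the atoms $A$ of $([Y]_l,[X]_{\hat l})$ that satisfy
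$$H\big([Y]_{l+m}\mid A\big)\ge(\alpha-\eps)m$$
have total probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Put $\Delta_l=d_{\hat l}+\dots+d_{\hat l+\hat m-1}$. Since $\sum_l\Delta_l\le\hat m\log B$, it suffices to consider those $l$ with $\Delta_l\le1$. Given $[X]_{\hat l}$, the variable $[Y]_l$ takes $O(1)$ values. Hence the non-negative quantity $\hat m-H([X_{\hat l}]_{\hat m}\mid A)$ has mean at most $\Delta_l+O(1)=O(1)$ over the atoms.

Let $\delta$ be given by Lemma \ref{lem:robust} for $\eps/2$. If $m$ is large, then by Markov's inequality the above quantity is at most $\delta m$ with probability at least $1-\eps$. On each such atom, apply Lemma \ref{lem:robust} to $f^{J_{\hat l}}$ and $X_{\hat l}$, with $N=m$. This gives $H([Y]_{l+m}\mid A)\ge(\alpha-\eps/2)m-O(1)$.
\end{proof}

\subsection{Theorem A' implies Theorem A}
Assume that $\alpha=1$, and fix $\eps>0$. Let $B_k$ be the set of $x\in[0,1)$ such that the dyadic square of side $2^{-k}$ containing $(x,W(x))$ has $\mu$-measure greater than $2^{-k(D-\eps)}$. We claim that $|B_k|\le k^{-2}$ for all large $k$.

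Otherwise, some dyadic interval $J$ of level $k$ satisfies $|B_k\cap J|>k^{-2}|J|$. Let $X$ be uniform on the image of $B_k\cap J$ under the increasing affine map from $J$ onto $[0,1)$. Its density is at most $k^2$. The column over $J$ has measure $2^{-k}$, so it contains at most $2^{k(1-\kappa-\eps)}$ of the squares in question. Thus $W^J(X)$ lies in the union of that many intervals of length $2^{-(1-\kappa)k}$. With $N=\lfloor(1-\kappa)k\rfloor$, we get
$$H\big([W^J(X)]_N\big)\le N-\eps k+O(1).$$
For large $k$ this contradicts Lemma \ref{lem:robust}, and the claim follows.

By the Borel--Cantelli lemma, the lower local dimension of $\mu$ along dyadic squares is at least $D$ almost everywhere. The upper local dimension is at most $\dim_B\graph W=D$ almost everywhere. As is well known, dyadic squares and balls give the same local dimensions almost everywhere. This proves Theorem A. \qed

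\section{Entropy increase}\label{sec:increase}

The goal of this section is the following theorem, in which Osgood's condition plays no role.

\begin{thmC}
Suppose that $\alpha<1$, and let $R>0$. There is $c\in(0,1)$ such that the following holds for all large $N$. Let $f,f'\in\F$ and $g=f'-f$, and let $X$ be a random point of $[0,1)$. Assume that
\begin{enumerate}
\item[(C.1)] $|g(x)-g(y)|\le R|x-y|^\beta$ for all $x,y\in[0,1]$;
\item[(C.2)] $X$ has density at most $N^4$;
\item[(C.3)] $H([g(X)]_N)\ge\frac{1+\alpha}2N$.
\end{enumerate}
Then
$$H\big([f(X)]_N\big)+H\big([f'(X)]_N\big)\ge2(\alpha+c)N.$$
\end{thmC}

\subsection{Hochman's theorem}
For a compactly supported probability measure $\rho$ on $\R$, write $H_m(\rho)=\frac1mH([Y]_m)$, where $Y$ has law $\rho$. A \emph{component of level $i$} of $\rho$ is its conditional measure on a dyadic interval of level $i$, rescaled to $[0,1)$. A random component of level $i$ is obtained by choosing the interval according to $\rho$.

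\begin{theorem}[{\cite[Theorem 2.7]{Ho}}]\label{thm:hochman}
For every $\eps>0$ and $m\ge1$ there is $\delta>0$ such that the following holds for all large $M$. Let $\rho,\rho'$ be probability measures on $[0,1]$ with $H_M(\rho*\rho')<H_M(\rho)+\delta$. Then there are disjoint sets $\mathcal I,\mathcal I'\subset\{1,\dots,M\}$ with $\#(\mathcal I\cup\mathcal I')>(1-\eps)M$ such that:
\begin{itemize}
\item for $i\in\mathcal I$, a random component of level $i$ of $\rho$ has $H_m>1-\eps$ with probability greater than $1-\eps$;
\item for $i\in\mathcal I'$, a random component of level $i$ of $\rho'$ has $H_m<\eps$ with probability greater than $1-\eps$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:hochman}
For $\eps\in(0,1/10)$ and $m\ge1$ there is $\delta>0$ such that the following holds for all large $M$. Let $\rho,\rho'$ be probability measures on $[0,1]$ such that
\begin{enumerate}
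\item[(a)] if $i$ is uniform in $\{1,\dots,M\}$, then a random component of level $i$ of $\rho$ has $H_m>1-\eps$ with probability at most $\eps$;
\item[(b)] $H_M(\rho')\ge10\eps$.
\end{enumerate}
Then $H_M(\rho*\rho')\ge H_M(\rho)+\delta$.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{thm:hochman} applies. By (a) we have $\#\mathcal I\le2\eps M$, so $\#\mathcal I'\ge(1-3\eps)M$. Then (E4) gives $H_M(\rho')\le5\eps+O(m/M)$, contrary to (b).
\end{proof}

\subsection{Proof of Theorem C}
In this proof, constants may also depend on $R$. Put
$$\theta=1-\alpha,\qquad\eps=\theta/100,\qquad\gamma=\theta\eps^2/8 .$$
Fix $m\ge m(\gamma)$ as in Lemma \ref{lem:atoms}, and let $\delta$ be given by Corollary \ref{cor:hochman} for $\eps$ and $m$. Next choose a large integer $M$, then a small $\eta\in(0,\gamma)$ depending on $M$, and then an integer $M_1\ge m(\eta)$. Terms $o(1)$ tend to zero as $N\to\infty$ with these parameters fixed, uniformly in $f,f',X$. We write $\E_n$ for the average over $0\le n<N$.

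Let $Y=f(X)$, $V=g(X)$ and $Y'=Y+V=f'(X)$. By Lemma \ref{lem:robust} and (C.2), for large $N$,
\begin{equation}\label{eq:both}
H([Y]_N)\ge(\alpha-\eta/2)N\qquad\text{and}\qquad H([Y']_N)\ge(\alpha-\eta/2)N.
\end{equation}
We shall assume that
\begin{equation}\label{eq:assume}
H([Y]_N)\le(\alpha+\eta)N,
\end{equation}
and deduce that $H([Y']_N)\ge(\alpha+\eta)N$. This proves the theorem with $c=\eta/4$.

Let $k(n)=\lceil(n+M)/\beta\rceil$, and let $V_n$ be the value of $g$ at the left endpoint of $J_{k(n)}$. Then $V_n$ is a function of $[X]_{k(n)}$, and $|V-V_n|\le R2^{-n-M}$ by (C.1). Since $\beta>\kappa$, all but boundedly many $n$ satisfy
\begin{equation}\label{eq:early}
k(n)\le(n-M_1)/\kappa .
\end{equation}
The other values of $n$ contribute $o(1)$ to all the averages below.

Put $Q_n=([Y]_n,[V_n]_n)$. On each atom of $Q_n$, let $\rho$ and $\rho'$ be the conditional laws of $2^nY-[Y]_n$ and $2^nV_n-[V_n]_n$. We regard $(\rho,\rho')$ as random, by choosing $n$ uniformly and then choosing an atom according to its probability.

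\medskip
{\bf Step 1: the early digits of $X$ carry little information.} Put
$$\mathcal J_n=I\big([Y]_{n+M};[X]_{k(n)}\mid[Y]_n\big).$$
We claim that
\begin{equation}\label{eq:info}
\E_n\mathcal J_n\le3\eta M+o(1).
\end{equation}
For $l\ge0$, let $r=r(l)$ be the largest multiple of $M_1$ not exceeding $l$, and put $j_l=I([Y]_{l+1};[X]_{\hat r}\mid[Y]_l)\in[0,1]$. For each multiple $r$ of $M_1$, the chain rule gives
$$\sum_{l=r}^{r+M_1-1}j_l=H\big([Y]_{r+M_1}\mid[Y]_r\big)-H\big([Y]_{r+M_1}\mid[Y]_r,[X]_{\hat r}\big).$$
By Lemma \ref{lem:atoms}, the last entropy is at least $(\alpha-2\eta)M_1$ for all but $o(N)$ values of $r$. Together with \eqref{eq:assume}, this yields $\sum_{l<N}j_l\le3\eta N+o(N)$. If \eqref{eq:early} holds and $l\ge n$, then $[X]_{k(n)}$ is a function of $[X]_{\hat r}$ with $r=r(l)$. Hence $\mathcal J_n\le j_n+\dots+j_{n+M-1}$, and \eqref{eq:info} follows.

\medskip
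{\bf Step 2: condition (a) holds with probability at least $1-\eps$.} Choose $i$ uniformly in $\{1,\dots,M\}$ and put $l=n+i$. Let $u$ be the value of $H_m$ on a random component of level $i$ of $\rho$. Equivalently, $u=\frac1mH([Y]_{l+m}\mid A)$, where $A$ is a random atom of $([Y]_l,[V_n]_n)$. Conditioning reduces entropy, so (E4) and \eqref{eq:assume} give
$$\E u\le\alpha+\eta+o(1).$$
Define $\tilde u$ in the same way from the atoms of $([Y]_l,[X]_{\hat l})$. When \eqref{eq:early} holds, these atoms refine the previous ones, and concavity gives $u\ge\E(\tilde u\mid n,i,A)$. By Jensen's inequality and Lemma \ref{lem:atoms},
$$\E(\alpha-\gamma-u)^+\le\E(\alpha-\gamma-\tilde u)^++o(1)\le\gamma+o(1).$$
Therefore $\E(u-\alpha+\gamma)^+\le\eta+2\gamma+o(1)\le4\gamma$. If $u>1-\eps$, then $u-\alpha+\gamma\ge\theta/2$. So
$$\PP(u>1-\eps)\le8\gamma/\theta=\eps^2 .$$
By Markov's inequality, $\rho$ satisfies condition (a) of Corollary \ref{cor:hochman} with probability at least $1-\eps$.

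\medskip
{\bf Step 3: condition (b) holds with probability at least $\theta/5$.} By (E1), (E4), (C.3) and \eqref{eq:assume},
\begin{align*}
\E H_M(\rho')&\ge\frac1M\E_nH\big([V]_{n+M}\mid[V]_n,[Y]_N\big)-O(1/M)\\
&\ge\frac1N\big(H([V]_N)-H([Y]_N)\big)-O(1/M)-o(1)\\
&\ge\theta/2-\eta-O(1/M)-o(1)\ge\theta/3 .
\end{align*}
Since $H_M(\rho')\le1$ and $10\eps=\theta/10$, the assertion follows.

\medskip
{\bf Step 4: conclusion.} Conditions (a) and (b) hold together with probability at least $\theta/6$. In all cases $H_M(\rho*\rho')\ge H_M(\rho)-O(1/M)$, by concavity and (E1). Moreover, \eqref{eq:both} and \eqref{eq:info} give
$$\E H_M(\rho)\ge\frac1M\E_n\Big(H\big([Y]_{n+M}\mid[Y]_n\big)-\mathcal J_n\Big)\ge\alpha-4\eta-o(1).$$
So Corollary \ref{cor:hochman} implies
\begin{equation}\label{eq:conv}
\E H_M(\rho*\rho')\ge\alpha+\delta\theta/6-4\eta-O(1/M)-o(1).
\end{equation}

By the chain rule, $I([Y]_{n+M};[V_n]_{n+M}\mid Q_n)\le\mathcal J_n$. On an atom of $Q_n$, consider the total variation distance between the joint law of these two variables and the product of their laws. By (E3) and \eqref{eq:info}, its mean is at most $2\sqrt{\eta M}$ for large $N$. On the atom, the sum $[Y]_{n+M}+[V_n]_{n+M}$ takes at most $2^{M+1}$ values and differs from $[Y']_{n+M}$ by $O(1)$. Thus (E1) and (E2) give
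$$\frac1M\E_nH\big([Y']_{n+M}\mid Q_n\big)\ge\E H_M(\rho*\rho')-4\sqrt{\eta M}-O(1/M).$$
Finally, $Q_n$ determines $[Y']_n$ up to $O(1)$ choices, so
$$H\big([Y']_{n+M}\mid[Y']_n\big)\ge H\big([Y']_{n+M}\mid Q_n\big)-O(1).$$
Combining these inequalities with (E4) and \eqref{eq:conv}, we obtain
$$\frac1NH([Y']_N)\ge\alpha+\delta\theta/6-4\eta-4\sqrt{\eta M}-O(1/M)-o(1).$$
The number $\delta$ was fixed before $M$, and $M$ before $\eta$. With $M$ large enough and $\eta$ small enough, the right side exceeds $\alpha+\eta$ for all large $N$. \qed

\section{Proof of Theorem A'}\label{sec:Ap}

\subsection{Sets on which a continuous function is spread out}

\begin{lemma}\label{lem:tree}
Let $\omega$ be a modulus, and let $g:[0,1]\to\R$ satisfy $g(0)=0$, $\max|g|=v>0$ and $|g(x)-g(y)|\le\omega(|x-y|)$. There are sets $[0,1)=S_0\supset S_1\supset\cdots$, where $S_k$ is a union of dyadic intervals of level $k$, such that
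\begin{equation}\label{eq:tree1}
|S_k|\ge\frac v2\cdot\frac{2^{-k}}{\omega(2^{-k})},
\end{equation}
and, for every interval $E\subset\R$,
\begin{equation}\label{eq:tree2}
\big|\{x\in S_k:g(x)\in E\}\big|\le\frac2v\big(|E|+4\omega(2^{-k})\big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\max g=v$. Let $G(x)=\max_{[0,x]}g$. For a dyadic interval $J=[a,a')$, put $w(J)=G(a')-G(a)$, so that $0\le w(J)\le\omega(|J|)$. Call $J$ \emph{steep} if $w(J)\ge v|J|/2$. Let $S_k$ be the union of the intervals of level $k$ that are steep and have only steep ancestors.

The complement of $S_k$ is a disjoint union of intervals that are not steep, and the sum of $w$ over them is at most $v/2$. So the sum of $w$ over the intervals of level $k$ in $S_k$ is at least $v/2$. This proves \eqref{eq:tree1}.

If $J=[a,a')$ is steep, then $g$ takes the value $G(a')$ in $[a,a']$. If moreover $J$ has level $k$ and $g(J)$ meets $E$, then $[G(a),G(a')]$ lies in the $2\omega(2^{-k})$-neighbourhood of $E$. These intervals $[G(a),G(a')]$ have disjoint interiors and lengths at least $v|J|/2$. This proves \eqref{eq:tree2}.
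\end{proof}

\subsection{Stopping times}
A \emph{stopping time} is a bounded function $\tau=\tau(U)$ with positive integer values such that each set $\{\tau=k\}$ is a union of dyadic intervals of level $k$. From now on, $J_k$ is the dyadic interval of level $k$ containing $U$. For $f\in\F$, put
$$h_f(n)=H\big([f(U)]_{\kappa n}\big),\qquad\mathcal H(f,\tau)=\sum_k\PP(\tau=k)\,H\big([f(U)]_{\kappa k}\mid\tau=k\big).$$

\begin{lemma}\label{lem:chain}
There is a constant $C_1$ such that for every $f\in\F$, every $n$ and every stopping time $\tau\le n$,
$$h_f(n)\ge\mathcal H(f,\tau)-C_1+\E\,h_{f^{J_\tau}}(n-\tau).$$
\end{lemma}

\begin{proof}
Let $Y=f(U)$. Then
$$h_f(n)\ge H\big([Y]_{\kappa n}\mid\tau\big)=\mathcal H(f,\tau)+H\big([Y]_{\kappa n}\mid\tau,[Y]_{\kappa\tau}\big).$$
The interval $J_\tau$ determines $\tau$, and it determines $[Y]_{\kappa\tau}$ up to $O(1)$ choices. So the last term is at least $H([Y]_{\kappa n}\mid J_\tau)-O(1)$. Given $J_\tau$, the point $U$ is uniform on $J_\tau$, and (E1) applies.
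\end{proof}

\subsection{Proof of Theorem A'}
Suppose, for a contradiction, that $\alpha<1$. Take $\xi$ from Lemma \ref{lem:flip}. By continuity, there are a non-empty open set $Z\subset K$ and $v_0>0$ such that the functions
$$g_{z,t}=f_{z+\xi,t}-f_{z,t},\qquad z\in Z,\quad t\in[1,b],$$
satisfy $\max_{[0,1]}|g_{z,t}|\ge v_0$. Since $\xi_n=0$ for $n\ge0$, we have $F_{z+\xi}-F_z=\Gamma_{z+\xi}-\Gamma_z$. By Lemma \ref{lem:modulus}, there are an Osgood modulus $\omega$ and $R>0$ such that, for all these functions,
$$|g_{z,t}(x)-g_{z,t}(y)|\le\omega(|x-y|),\qquad\omega(s)\le Rs^\beta .$$

Let $c$ be given by Theorem C. Put $p=\nu(Z)/2>0$ and $\eps=cp/4$. By Lemma \ref{lem:uniform}, we can fix an integer $M$ such that the constant stopping time $M$ satisfies
\begin{equation}\label{eq:base}
\mathcal H(f,M)-C_1\ge(\alpha-\eps)\kappa M\qquad\text{for all }f\in\F.
\end{equation}
Let $L$ be a large integer. Call $f\in\F$ \emph{good} if there is a stopping time $\tau$ with values in $\{M,2M,\dots,LM\}$ such that
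\begin{equation}\label{eq:good}
\mathcal H(f,\tau)-C_1\ge(\alpha+c/2)\,\kappa\,\E\tau .
\end{equation}
There are finitely many such stopping times, so the good functions form a Borel set.

\begin{lemma}\label{lem:good}
If $L$ is large enough, then $\nu\{z:f_{z,t}\text{ is good}\}\ge p$ for every $t\in[1,b]$.
\end{lemma}

\begin{proof}
Since $\nu$ is invariant under translation by $\xi$, it suffices to show that for each $z\in Z$ one of the functions $f=f_{z,t}$ and $f'=f_{z+\xi,t}$ is good. Apply Lemma \ref{lem:tree} to $g=g_{z,t}$. Let $\tau$ be the least $k\in\{M,2M,\dots,LM\}$ with $U\notin S_k$, or $LM$ if there is none. By \eqref{eq:tree1},
$$\E\tau=M\sum_{i<L}|S_{iM}|\ge\sum_{k<LM}|S_k|\ge\frac{v_0}2\sum_{k<LM}\frac{2^{-k}}{\omega(2^{-k})}.$$
By Osgood's condition, $\E\tau\to\infty$ as $L\to\infty$, uniformly in $z$ and $t$.

Let $k_0$ be a large constant, independent of $L,z,t$. Call $k$ \emph{regular} if $k\ge k_0$ and $\PP(\tau=k)\ge k^{-3}$. The other values of $k$ contribute at most $k_0+2$ to $\E\tau$.

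Let $k$ be regular, let $N=\lfloor\kappa k\rfloor$, and let $X$ have the law of $U$ given $\tau=k$. Then $X$ has density at most $k^3\le N^4$ and takes its values in $S_{k-M}$. As $\beta>\kappa$ and $k_0$ is large, we have $\omega(2^{M-k})\le2^{-N}$. By \eqref{eq:tree2}, every value of $[g(X)]_N$ has probability at most $10v_0^{-1}k^32^{-N}$. Hence $H([g(X)]_N)\ge N-O(\log N)$, and Theorem C applies to $f,f',X$. Summing over the regular $k$, we get
$$\mathcal H(f,\tau)+\mathcal H(f',\tau)\ge2(\alpha+c)\big(\kappa\,\E\tau-k_0-3\big).$$
When $\E\tau$ is large enough, $f$ or $f'$ therefore satisfies \eqref{eq:good}.
\end{proof}

Fix such an $L$. For $f\in\F$ and a non-negative multiple $n$ of $M$, put
$$T_f(n)=M\sum_{0\le i<n/M}\PP\big(f^{J_{iM}}\text{ is good}\big).$$
We prove by induction on $n$ that every $f\in\F$ satisfies
\begin{equation}\label{eq:induction}
h_f(n)\ge(\alpha-\eps)\kappa n+\frac c2\,\kappa\,T_f(n)-2LM .
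\end{equation}
For $n<LM$ the right side is negative. Let $n\ge LM$. If $f$ is good, take $\tau$ as in \eqref{eq:good} and put $\chi=1$. Otherwise take $\tau=M$ and $\chi=0$. By \eqref{eq:base} and \eqref{eq:good}, in both cases
$$\mathcal H(f,\tau)-C_1\ge\Big(\alpha-\eps+\frac c2\chi\Big)\kappa\,\E\tau .$$
Splitting the sum that defines $T_f(n)$ according to whether $iM<\tau$, we also have
$$T_f(n)\le\chi\,\E\tau+\E\,T_{f^{J_\tau}}(n-\tau).$$
Lemma \ref{lem:chain} and the induction hypothesis for $f^{J_\tau}$ now give \eqref{eq:induction}.

Finally, take $f=F_z=f_{z,1}$ and integrate over $z$. By \eqref{eq:blowup} and Lemma \ref{lem:good}, for each dyadic interval $J$ the function $F_z^J$ is good with $\nu$-probability at least $p$. Thus $\int T_{F_z}(n)\,d\nu(z)\ge pn$. Dividing \eqref{eq:induction} by $\kappa n$ and letting $n\to\infty$, we obtain
$$\alpha\ge\alpha-\eps+cp/2>\alpha .$$
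This contradiction proves Theorem A'. \qed

\section{Proofs of Theorem B and Main Theorems 2, 3}\label{sec:examples}

\subsection{Proof of Theorem B}
Let $P(v)=|\{x\in[0,1):\phi(x)=v\}|$ and $\ell(x)=-\log P(\phi(x))$, so that $\int_0^1\ell=h$. For almost every $x$, the sequence $(b^jx)$ is equidistributed modulo $1$ \cite[Chapter 1, \S4]{KN}. Also, $\int_0^1|\psi(b^jx)|\,dx\le2\int_0^1|\psi|$ for every $\Z$-periodic $\psi$ and $j\ge0$. Approximating $\ell$ by continuous functions, we conclude that $\frac1n\sum_{j<n}\ell(b^jx)\to h$ in $L^1[0,1]$. Along a subsequence, the convergence holds on a set $A\subset[0,1)$ of full measure.

Fix $\eps>0$, and let $A_n$ be the set of $x\in[0,1)$ with $\prod_{j<n}P(\phi(b^jx))\ge2^{-(h+\eps)n}$. On $A_n$, the vector $(\phi(b^jx))_{j<n}$ takes at most $2^{(h+\eps)n}$ values, and it determines $W(x)$ up to $O(\lambda^n)$. So the graph over $A_n$ is covered by $O(2^{(h+\eps)n}\lambda^{-n})$ squares of side $\lambda^n$. Every point of $A$ lies in infinitely many $A_n$. The graph over $A$ therefore has Hausdorff dimension at most $1+(h+\eps)/\log(1/\lambda)$, for every $\eps>0$. \qed

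\subsection{Proof of Main Theorem 2}
Normalize $\omega(1)=1$, and put
$$L_k=\min\big\{2^k\omega(2^{-k}),\,(k+3)^2/9\big\},\qquad r(k)=\lfloor\log L_k\rfloor .$$
Then $L_0=1$, $L_k\le L_{k+1}\le2L_k$ and $\sum_k1/L_k<\infty$. Call $k\ge1$ \emph{forced} if $r(k)>r(k-1)$. Exactly $r(k)$ of the integers $1,\dots,k$ are forced.

Let $G$ be the distribution function of a random point of $[0,1]$ whose binary digits are $0$ at the forced places, and independent and uniform at the others. On a dyadic interval of level $k$, the function $G$ increases by at most $2^{r(k)-k}\le2^{-k}L_k$. Hence $G$ has modulus $\omega$, and it is H\"older continuous with every exponent less than $1$.

Let $T(x)$ be the first forced place at which $x$ has the digit $1$. The function $G$ is constant on the dyadic interval of level $T(x)$ containing $x$, and
$$\int_0^1T=\sum_{k\ge0}2^{-r(k)}\le2\sum_{k\ge0}\frac1{L_k}<\infty .$$
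For an integer $q\ge2$, define a periodic function $\phi$ by
$$\phi(x)=\begin{cases}G(2^qx),&0\le x\le2^{-q},\\1-G(2^qx-1),&2^{-q}\le x\le2^{1-q},\\0,&2^{1-q}\le x\le1.\end{cases}$$
It has the required regularity. Its distribution is purely atomic, with entropy
$$h\le2^{1-q}\Big(q+\int_0^1T\Big)-\log(1-2^{1-q}),$$
which tends to $0$ as $q\to\infty$. For large $q$, Theorem B gives the assertion about $\mu$. Since $\phi\ge0$ and $\phi(0)=0$, we have $F_0\ge\phi$. So $\phi$ is non-degenerate, and $\dim_B\graph W=D$ by Lemma \ref{lem:dicho}. \qed

\subsection{Proof of Main Theorem 3}
We now use digits in base $b$. Put $r(k)=\lfloor(1-\beta)k\rfloor$, and again call $k$ forced if $r(k)>r(k-1)$. Any $s=\lceil1/(1-\beta)\rceil$ consecutive positive integers include a forced one. Let $G$ be the distribution function of a random point whose digits are $0$ at the forced places, and independent and uniform at the others. On a $b$-adic interval of level $k$ it increases by at most $b^{r(k)-k}\le b^{-\beta k}$, so it is $\beta$-H\"older.

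Let $q\ge s+3$. The two words $1^{q-2}00$ and $1^{q-2}01$, which we call \emph{markers}, define adjacent $b$-adic intervals $[y,y+b^{-q})$ and $[y+b^{-q},y+2b^{-q})$. Let $\phi(x)$ be $G(b^q(x-y))$ on the first, $1-G(b^q(x-y)-1)$ on the second, and $0$ on the rest of $[0,1)$. The periodic extension of $\phi$ is $\beta$-H\"older and non-negative, and $\phi(0)=0$. As above, $\dim_B\graph W=D$.

Fix $\eta>0$. We show that $\dim_H\graph W\le2-\kappa/\beta+4\eta/\kappa$ when $q$ is large. The covering argument follows McMullen's for self-affine carpets \cite{Mc}.

\medskip
{\bf Episodes.} Let $x=0.x_1x_2\ldots\in[0,1)$. Call $n\ge0$ a \emph{start} if $x_{n+1}\ldots x_{n+q}$ is a marker. If $n$ is not a start, then $\phi(b^nx)=0$. Distinct starts differ by at least $q-1$.

For a start $n$, let $e(n)$ be the least number $n+q+k$ such that $k$ is forced and $x_{n+q+k}\ne0$, and let $n'$ be the next start. Either may be infinite. The value $\phi(b^nx)$ is determined by the digits in the places $(n,e(n)]$. If $n'$ is finite, then the $s$ places $n'+2,\dots,n'+s+1$ lie beyond $n+q$ and carry the digit $1$. Hence
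\begin{equation}\label{eq:end}
e(n)\le n'+s+1 .
\end{equation}
The \emph{episode} of $n$ is the set of places $(n,\min\{e(n),n'\}]$. Episodes are pairwise disjoint. Let $a(L)$ be the number of places in $[1,L]$ that belong to episodes.

The \emph{$L$-pattern} of $x$ is the list of the non-empty intersections of its episodes with $[1,L]$. It has at most $L/(q-1)+1$ members. If $q$ is large, then for all large $L$ there are at most $b^{\eta L}$ patterns, and a factor $2b^{s+3}$ for each episode contributes at most $b^{\eta L}$ in total. Once the pattern is fixed, any $l$ consecutive places of an episode can be filled in at most $2b^{\beta l+2}$ ways. Indeed, there are two markers, and the digit in every forced place of the episode is $0$, except possibly in its last place.

\medskip
{\bf The covering.} Let $m=\lfloor\kappa L\rfloor$, so that $b^{-m}$ is comparable to $\lambda^L$. Consider the points $x$ with a given $L$-pattern. The number of possible words $x_1\ldots x_m$ is at most
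$$b^{\,m-(1-\beta)a(m)+\eta L}.$$
Fix one of these words. Over the corresponding interval, the graph is covered by $O(b^{(1-\kappa)m})$ squares of side $b^{-m}$, because $W$ is $\kappa$-H\"older.

There is a second bound. Specify also the digits in those places of $(m,L]$ that belong to an episode or to the $s+1$ places following one. This can be done in at most $b^{\beta(a(L)-a(m))+\eta L}$ ways. By \eqref{eq:end}, for each start $n<L$ we then know all the digits in $(n,\min\{e(n),L\}]$, and hence we know $\phi(b^nx)$ up to $O(b^{-\beta(L-n)})$. As $\beta>\kappa$, this determines $W(x)$ up to $O(\lambda^L)$.

The graph over the points with the given pattern is therefore covered by $O(b^{\Theta+2\eta L})$ squares of side $b^{-m}$, where
$$\Theta=m-(1-\beta)a(m)+\min\big\{\beta(a(L)-a(m)),\,(1-\kappa)m\big\}.$$
Let $E_L$ be the set of $x$ with $a(L)/L\le a(m)/m+\eta$. This condition depends only on the $L$-pattern. For such a pattern, put $t=a(m)/m$. Then
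$$\Theta\le m\Big(1-(1-\beta)t+(1-\kappa)\min\{\beta t/\kappa,\,1\}\Big)+\eta L+O(1).$$
The expression in the large brackets increases for $t\le\kappa/\beta$ and decreases afterwards, and its maximum is $2-\kappa/\beta$. Summing over the patterns, we cover the graph over $E_L$ by
$$O\big(b^{\,m(2-\kappa/\beta)+4\eta L}\big)$$
squares of side $b^{-m}$.

Every $x$ belongs to $E_L$ for infinitely many $L$: take a sequence of $L$ along which $a(L)/L$ tends to its lower limit. It follows that $\dim_H\graph W\le2-\kappa/\beta+4\eta/\kappa$. Choosing $\eta=\kappa\eps/4$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BBR} K. Bara\'nski, B. B\'ar\'any and J. Romanowska, \emph{On the dimension of the graph of the classical Weierstrass function}, Adv. Math. 265 (2014), 32--59.

\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019), 601--659.

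\bibitem{BH} T. Bousch and Y. Heurteaux, \emph{Caloric measure on domains bounded by Weierstrass-type graphs}, Ann. Acad. Sci. Fenn. Math. 25 (2000), 501--522.

\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.

\bibitem{HL} T.-Y. Hu and K.-S. Lau, \emph{Fractal dimensions and singularities of the Weierstrass type functions}, Trans. Amer. Math. Soc. 335 (1993), 649--665.

\bibitem{KMY} J. L. Kaplan, J. Mallet-Paret and J. A. Yorke, \emph{The Lyapunov dimension of a nowhere differentiable attracting torus}, Ergodic Theory Dynam. Systems 4 (1984), 261--281.

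\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, 1974.

\bibitem{Le} F. Ledrappier, \emph{On the dimension of some graphs}, Contemp. Math. 135 (1992), 285--293.

\bibitem{LPTX} J. Li, W. Pan, Y. Tong and D. Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem{Liu} P. Liu, \emph{Hausdorff dimension of graphs of Weierstrass-type functions}, arXiv:2612.15169.

\bibitem{Ma} B. B. Mandelbrot, \emph{Fractals: Form, Chance, and Dimension}, Freeman, 1977.

\bibitem{MW} R. D. Mauldin and S. C. Williams, \emph{On the Hausdorff dimension of some graphs}, Trans. Amer. Math. Soc. 298 (1986), 793--803.

\bibitem{Mc} C. McMullen, \emph{The Hausdorff dimension of general Sierpi\'nski carpets}, Nagoya Math. J. 96 (1984), 1--9.

\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{On the Hausdorff dimension of some fractal sets}, Studia Math. 93 (1989), 155--186.

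\bibitem{RS} H. Ren and W. Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. 226 (2021), 1057--1100.

\bibitem{Sh} W. Shen, \emph{Hausdorff dimension of the graphs of the classical Weierstrass functions}, Math. Z. 289 (2018), 223--266.

\end{thebibliography}

\end{document}
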